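\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\AAA}{\mathcal A}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\un}{\mathrm u}
\newcommand{\st}{\mathrm s}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Exponentially small splitting of separatrices for general analytic systems:
a Melnikov formula from the resonances of the saddle}
\author{Claude}
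\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an arbitrary analytic Hamiltonian with one degree of freedom and fast
periodic time dependence, whose average has a homoclinic loop to a hyperbolic saddle.
The forcing need be neither small nor polynomial. At imaginary frequencies the saddle
becomes elliptic and crosses the resonances $1:n$. The resonant coefficients $g_n$ are
given by a finite recursion on Taylor coefficients. We prove that the splitting of the
separatrices is the Melnikov integral of $\sum g_ne^{nu}$, up to an error of the order
of the square of the usual exponentially small bound.

The resonances also decide whether the separatrices split at all. When they split, we
obtain a lower bound with an explicit exponent along a sequence of frequencies. For
periodic potentials with a fixed non-degenerate maximum, we show that every nontrivial
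time dependence splits the separatrices.
\end{abstract}

\section{Introduction}

This paper deals with systems
\begin{equation}\label{eq:sys}
\dot x=\pa_yH(x,y,t/\eps;\eps),\qquad \dot y=-\pa_xH(x,y,t/\eps;\eps),
\end{equation}
where $H$ is analytic in $(x,y,\eps)$ and $2\pi$-periodic in $\tau=t/\eps$, and
$\eps>0$ is small. Suppose that the averaged system has a hyperbolic saddle with a
homoclinic loop. Then \eqref{eq:sys} has a periodic orbit with Floquet exponents
$\pm\lambda(\eps)$, and we want to know the area $\AAA$ of the lobes between its
invariant manifolds. Put $\nu=1/(\eps\lambda(\eps))$. It is known that
$\AAA=\OO(e^{-b\nu})$ for every $b<a$, if the loop, with time normalized by the
eigenvalue, extends to the strip $|\Im u|<a$ within the domain of $H$.

Baldom\'a, Fontich, Guardia and Seara \cite{BFGS} proved asymptotic formulas of the form
$K\nu^\beta e^{-a\nu}$ for a large class of polynomial and trigonometric Hamiltonians.
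They showed that the Melnikov integral can predict both $K$ and $\beta$ wrongly, and
that the true constant then comes from an inner equation at the complex singularity of
the loop. They regarded the computation of the leading order for general analytic
Hamiltonians as out of reach.

Two things are lost in that generality. There is no inner equation, since the forcing
may have essential singularities or a natural boundary. There is also no reason to
expect a power law, since already the Melnikov integral is the Fourier transform of a
general analytic function. What one can ask for is a function, independent of $\eps$ and
computable from $H$, whose Melnikov integral is the \emph{true} splitting. We show that
such a function exists and is determined by the Taylor series of $H$ at the saddle.

For $\nu=in$ the multipliers of the periodic orbit are $e^{\pm2\pi i/n}$. Let $g_n$ be the
resonant coefficient of order $n$ at this value of the parameter, and let
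$G(u)=\sum g_ne^{nu}$. The results are as follows.
\begin{itemize}
\item For every $B<2a$ and a suitable contour $\Gamma$,
\[
\AAA=4\Big|\int_\Gamma G(u)e^{i\nu u}\,du\Big|+\OO(e^{-B\nu})
\]
(Theorem \ref{th:formula}). In particular, if the first singularity of $G$ above the real
axis has height at most $2a$, this height is the exact exponential rate of the
splitting.
\item The separatrices coincide for all small $\eps$ if and only if no resonance close to
$\eps=0$ obstructs the formal invariant manifolds. A single nonzero $g_n$ with $n$ large
gives $\AAA\ge e^{-2\pi\nu}$ along a sequence $\eps\to0$ (Theorem \ref{th:criterion}).
\item For $H=y^2/2+V(x,\tau)$ on the cylinder, with a fixed non-degenerate global maximum
of $V$, the separatrices coincide for all small $\eps$ only if the system is autonomous
(Theorem \ref{th:rigid}).
\end{itemize}
The first two results also apply to analytic area preserving maps close to the identity.

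\subsection{Historical remarks}

For general analytic systems the classical results are upper bounds. They are due to
Neishtadt \cite{Nei}, Fontich and Sim\'o \cite{FS}, and Treschev \cite{Tre}.

The Melnikov prediction was justified in \cite{DS,Gel97} for forcings bounded by a
suitable power of $\eps$. The optimal power in the polynomial case was found in
\cite{BFGS}.

When that prediction fails, asymptotic formulas rest on an analysis near isolated complex
singularities. This goes back to Lazutkin's work on the standard map, completed by
Gelfreich \cite{Gel99}. It has been carried out for polynomial Hamiltonians
\cite{Bal,BFGS}, resonances of nearly integrable systems \cite{Gua}, the saddle-center
bifurcation \cite{GB}, degenerate forcings of the pendulum \cite{BSM} and generalized
standard maps \cite{BGM}. Treschev's continuous averaging \cite{Tre} also ends with a
Melnikov integral. Its integrand depends on $\eps$ and comes from an infinite system of
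differential equations.

Several ideas used below come from elsewhere. The Hamilton--Jacobi description of the
splitting, and the exponentially small estimates derived from it, follow Sauzin
\cite{Sau} and Lochak, Marco and Sauzin \cite{LMS}. The passage from coefficients to a
Mellin transform is Ramanujan's master theorem \cite{Har}. In linear scattering theory,
solutions with conditions at both ends were used by Beals and Coifman \cite{BC}, and
residues of Jost solutions serve as spectral data in the work of Gasymov \cite{Gas}. For
unfoldings of parabolic germs in one variable, the \'Ecalle--Voronin modulus is known to
govern nearby resonant fixed points \cite{MRR,Rou}. We are not aware of an earlier formula
of this kind for the splitting of separatrices.

Section \ref{sec:main} contains the statements and Section \ref{sec:heur} the idea of the
proof. In Section \ref{sec:descr} we deduce the two general theorems from five
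propositions, which are proved in Sections \ref{sec:coord}--\ref{sec:harm}. Section
\ref{sec:rigid} treats mechanical systems.

\section{Notation and main results}\label{sec:main}

\subsection{Notation and hypotheses}

We write $z=(x,y)$ and $\TT=\RR/2\pi\ZZ$. The Fourier coefficients of $f$ in $\tau$ are
$f^{[k]}$, and $\langle f\rangle=f^{[0]}$. Let $U$ be open in $\CC^2$ or in
$(\CC/2\pi\ZZ)\times\CC$.
\begin{description}
\item[HP1] $H(z,\tau;\eps)$ is $C^\infty$ on $U\times\TT\times\{|\eps|<\eps_0\}$,
holomorphic in $(z,\eps)$, and real for real arguments.
\item[HP2] $H_0=\langle H(\cdot\,;0)\rangle$ has a real saddle $O$ with eigenvalues
$\pm\lambda_0$, $\lambda_0>0$, and a real homoclinic orbit $z_0(t)$. We fix $a\in(0,\pi]$
such that $z_0(u/\lambda_0)$ extends holomorphically, with values in $U$, to $|\Im u|<a$.
\end{description}
Such an $a$ always exists, and nothing is assumed at the boundary of the strip.

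These hypotheses cover the hyperbolic systems $H_0+\mu\eps^\alpha H_1$ of \cite{BFGS} for all
$\mu$, all integers $\alpha\ge0$ and all degrees of $H_1$. (On the cylinder, a term
$x f(\tau)$ with $\langle f\rangle=0$ is removed by a translation of $y$.) They also cover
analytic families $P_\eps$ of exact area preserving maps with $P_0=\mathrm{Id}$ whose limit
flow has such a loop. Indeed, if $K(z;\eps)$ is the Hamiltonian of
$\pa_\eps P_\eps\circ P_\eps^{-1}$, then $P_\eps$ is the Poincar\'e map of
$H=\chi'(\tau)K(z;\chi(\tau)\eps)$, where $\chi$ increases from $0$ to $1$ on $[0,2\pi]$ and
is constant near the endpoints.

A homoclinic point of the Poincar\'e map is \emph{primary} if its orbit follows the loop
once. We let $\AAA$ be the largest algebraic area enclosed by the arcs of the two invariant
curves joining two primary homoclinic points. If there are exactly two primary homoclinic
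orbits, $\AAA$ is the area of a lobe. It vanishes exactly when the separatrices coincide.

\subsection{The resonant coefficients}\label{sec:res}

For small complex $\eps$, system \eqref{eq:sys} has a periodic orbit
$\gamma(\tau)=O+\OO(\eps)$. Its variational equation has solutions
$e^{\pm\lambda t}v_\pm(\tau)$, with $v_\pm$ periodic and $\lambda=\lambda_0+\OO(\eps)$. The
implicit function theorem, applied to $(P_\eps-\mathrm{Id})/\eps$ where $P_\eps$ is the
Poincar\'e map, shows that these objects can be taken holomorphic at $\eps=0$. We fix such
$v_\pm$, real for real $\eps$, with $\det(v_+,v_-)=1$ and with $v_+$ pointing along the loop.

From now on the parameter is $\nu=1/(\eps\lambda(\eps))$, with $|\nu|>\nu_*$ large, and the
time is $\lambda t$, so that $\dot\tau=\nu$. In the \emph{Floquet coordinates}
$z=\gamma+\xi v_++\eta v_-$ the Hamiltonian is $\xi\eta+F^0(\xi,\eta,\tau;\nu)$. Here
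$\lambda F^0$ is the part of degree at least three of
$H(\gamma+\xi v_++\eta v_-,\tau;\eps)$.

The formal unstable manifold is $\eta=\pa_\xi S$, where $S=\sum_{j\ge3}S_j(\tau;\nu)\xi^j$
solves $\nu\pa_\tau S+\xi\pa_\xi S+F^0(\xi,\pa_\xi S,\tau)=0$. This means
\begin{equation}\label{eq:rec}
(j+ik\nu)S_j^{[k]}=-R_j^{[k]},\qquad
R_j=\text{coefficient of $\xi^j$ in }F^0(\xi,\pa_\xi S,\tau).
\end{equation}
Since $R_j$ is a polynomial in $S_3,\dots,S_{j-1}$, each $S_j$ is meromorphic in $\nu$, with
poles in $i\mathbb Q$. At $\nu=in$ no divisor with $j<n$ vanishes. So, for any integer
$n_0>\nu_*$, we can define
\begin{equation}\label{eq:G}
g_n=R_n^{[1]}\big|_{\nu=in},\qquad G(u)=\sum_{n\ge n_0}g_ne^{nu}.
\end{equation}

Let $n,k$ be positive integers with $n/k>\nu_*$. We call $(n,k)$ an \emph{active resonance}
of the unstable manifold if $S_3,\dots,S_{n-1}$ are holomorphic at $\nu=in/k$ and $S_n$ is
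not. Thus $(n,1)$ is active if and only if $g_n\ne0$. The active resonances of the stable
manifold are those of the unstable manifold of the time-reversed system
$-H(z,-\tau;\eps)$. We put
\[
m=\min\{k:\ (n,k)\text{ is active, for one of the two manifolds, for infinitely many }n\},
\]
with $m=\infty$ if there is no such $k$. This number depends only on the Taylor series of $H$
at $O$.

\subsection{Main results}

\begin{theorem}[Main Theorem: the formula]\label{th:formula}
Assume \textbf{HP1} and \textbf{HP2}. The series $G$ converges for $\Re u$ sufficiently
negative and continues analytically to the strip $|\Im u|<a$.

Let $0<B<2a$, let $L$ be large enough, and let $\Gamma$ be the polygonal path with vertices
$-L+iB$, $0$, $L+iB$. Then $G$ continues analytically from $u=0$ along $\Gamma$ and, as
$\eps\to0^+$,
\begin{equation}\label{eq:main}
\AAA=4|M(\nu)|+\OO(e^{-B\nu}),\qquad M(\nu)=\int_\Gamma G(u)e^{i\nu u}\,du .
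\end{equation}
There is $K>0$ such that, whenever $\eps$ is small and $|M(\nu)|\ge Ke^{-B\nu}$, there are
exactly two primary homoclinic orbits and both are transversal.
\end{theorem}

Define the exponent of the splitting and the height of the first singularity of $G$ by
\[
\sigma=\liminf_{\nu\to+\infty}\frac1\nu\log\frac1\AAA,\qquad
a_G=\sup\{h:\ G\text{ continues analytically to }0\le\Im u<h\}.
\]

\begin{corollary}\label{cor:exp}
One has $\min(a_G,2a)\le\sigma\le a_G$.
\end{corollary}

\begin{theorem}[Main Theorem: splitting is decided at the saddle]\label{th:criterion}
Assume \textbf{HP1} and \textbf{HP2}.
\begin{enumerate}
\item If $m=\infty$, the separatrices coincide for all small $\eps>0$.
\item If $m<\infty$, then $\sigma\le m(2\pi-a)$.
\item There is $\nu_0$ such that a single active resonance $(n,k)$ with $n>k\nu_0$ implies
$m\le k$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:rigid}
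Let $H=y^2/2+V(x,\tau)$ satisfy \textbf{HP1} near the real cylinder. Suppose that
$V(0,\tau)=0$, $\pa_x^2V(0,\tau)<0$, and $V(x,\tau)<0$ for $0<x<2\pi$. If $V$ depends on
$\tau$, then $m<\infty$. Hence each of the two separatrices satisfies
$\AAA\ge e^{-C/\eps}$, for some $C$, along a sequence $\eps\to0$.
\end{theorem}

\subsubsection{Some comments about the results}
\begin{itemize}
\item For $H=H_0+\mu H_1$, to first order in $\mu$ and up to finitely many terms, $G$ is the
classical Melnikov integrand $\mu\lambda_0^{-1}H_1^{[1]}(z_0(u/\lambda_0))$. By
\eqref{eq:main}, the Stokes constants and the modified powers of $\eps$ found in \cite{BFGS}
are all contained in the sequence $g_n$.
\item The number $m$ does not depend on the loop. So one loop of a figure eight stays
unsplit for all small $\eps$ if and only if the other does.
\item Formula \eqref{eq:main} is an asymptotic equivalence for those $\eps$ for which
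$M(\nu)$ dominates the error. If $a_G\ge2a$ it is only an upper bound. The lower bounds are
stated along sequences; recall that $M(\nu)$ can vanish repeatedly when several singularities
have the same height. We do not treat parabolic points.
\end{itemize}

\subsubsection{Examples}

Consider $\ddot x=x+f(x,t/\eps)$ with $f=\OO(x^2)$. Here $\nu=1/\eps$, $\xi=(x+y)/2$ and
$\eta=y-x$. Parameterize the unstable manifold by $x=\zeta+\sum_{j\ge2}x_j(\tau)\zeta^j$ with
$\dot\zeta=\zeta$, and let $f_j$ be the coefficient of $\zeta^j$ in $f(x,\tau)$. The
coefficient of $\zeta^je^{ik\tau}$ in $\eta$ is $f_j^{[k]}/(j+1+ik\nu)$. Comparing the first
pole at $\nu=in$ with \eqref{eq:rec}, we get
\begin{equation}\label{eq:ex}
g_n=-\frac1nf_{n-1}^{[1]},\qquad\text{where}\quad
\big((j-kn)^2-1\big)x_j^{[k]}=f_j^{[k]}\quad(2\le j\le n-2).
\end{equation}
All these divisors are positive. This allows a positivity argument, of the kind used for the
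H\'enon map in \cite{GS}.

\begin{corollary}
Let $W(x)=\sum_{j\ge1}(-1)^jw_jx^{2j+1}$ be a nonzero entire function with all $w_j\ge0$, for
instance $\sin x-x$. For every $\mu>0$, the equation $\ddot x=x-x^3+\mu W(x)\cos(t/\eps)$
satisfies $\limsup_{\eps\to0}\eps\log\AAA=-\pi/2$.
\end{corollary}

\begin{proof}
We may take $a=\pi/2$. The substitution $x(\zeta)=iX(-i\zeta)$ turns the nonlinearity into
$X^3+\mu\cos\tau\sum w_jX^{2j+1}$, whose Taylor--Fourier coefficients are nonnegative. By
\eqref{eq:ex}, the coefficients of $X$ dominate those for $\mu=0$, where
$X_0=\zeta/(1-\zeta^2/8)$. Hence $g_n=0$ for odd $n$. For even $n$ we have
$g_n=(-1)^{n/2}|g_n|$, and $|g_n|$ is at least $\mu w_j/(2n)$ times the coefficient of
$\zeta^{n-1}$ in $X_0^{2j+1}$. So $\sum g_n\xi^n$ has a finite radius of convergence $r$, and
by Pringsheim's theorem it is singular at $\xi=\pm ir$. Thus $a_G=\pi/2$, and Corollary
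\ref{cor:exp} applies.
\end{proof}

\section{Heuristic ideas of the proof}\label{sec:heur}

Along the loop, the invariant manifolds are graphs $w=\pa_uT$ of solutions of
\begin{equation}\label{eq:HJ}
\nu\pa_\tau T+\pa_uT+F(u,\pa_uT,\tau;\nu)=0,
\end{equation}
where $F$ is small. The solution $T^\un$ decays as $u\to-\infty$ and $T^\st$ decays as
$u\to+\infty$. Two solutions differ, roughly, by a combination of the waves
$e^{ik(\tau-\nu u)}$.

For $\Im\nu>0$ the equation is elliptic. The waves with $k>0$ then decay at $-\infty$, and
those with $k<0$ decay at $+\infty$. So there is a third solution $T^+$, which is admissible
at both ends. It differs from $T^\un$ only by waves with $k>0$, and from $T^\st$ only by waves
with $k\le0$. The first harmonic of the splitting is therefore, up to sign and quadratic
errors, the coefficient $c(\nu)$ of $e^{i(\tau-\nu u)}$ in $T^+-T^\un$.

Now $T^+$ is holomorphic in a whole upper half-plane of $\nu$, while the Taylor series of
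$T^\un$ has poles at $\nu=in$. At these points $e^{-i\nu u}=\xi^n$, and $c(\nu)$ must have a
pole which cancels that of $S_n$. So $c$ has residues $-ig_n$. It grows at most
exponentially and decays in both real directions, and such a function is determined by its
residues.

\section{Description of the proofs of Theorems \ref{th:formula} and
\ref{th:criterion}}\label{sec:descr}

\subsection{Basic notation and coordinates}

Fix $0<b<b'<b''<a$. We denote by $C$ constants independent of $\nu$, and we increase $\nu_*$
when necessary. For functions on $Y\times\TT$, where $Y\subset\CC$, we use the norms
\[
\|f\|_\beta=\sum_{k\in\ZZ}\sup_{u\in Y}e^{\beta|\Re u|}|f^{[k]}(u)|,
\qquad\text{so that}\quad\|fg\|_{\beta+\beta'}\le\|f\|_\beta\|g\|_{\beta'} .
\]

\begin{proposition}\label{pr:coord}
There are $L_0,\rho>0$ and a symplectic immersion $(u,w)\mapsto z$, defined for
\[
u\in\mathcal U=\{|\Im u|<b''\}\cup\{|\Re u|>L_0\},\qquad|w|\le\rho e^{-|\Re u|},
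\]
in which the Hamiltonian is $w+F(u,w,\tau;\nu)$. It is smooth in $\tau\in\TT$, holomorphic in
$(u,w)$ and in $|\nu|>\nu_*$, and real for real arguments. As $\nu\to\infty$, the curve $w=0$
tends to the loop.

For $\Re u<-L_0$, the immersion and $F$ are holomorphic functions of
$(\xi,\eta)=(e^u,we^{-u})$ near $0$, and these coordinates differ from the Floquet coordinates
by terms of order two. The change $(u,w,\tau)\mapsto-(u,w,\tau)$ gives coordinates with the
same properties for the time-reversed system.

Write $F(w)$ for $F(u,w(u,\tau),\tau;\nu)$. If $Y\subset\mathcal U$ and $\|w\|_1\le\rho$, then
\begin{equation}\label{eq:F}
\begin{gathered}
\|F(0)\|_3+\|\pa_uF(0)\|_3\le C/|\nu|,\\
\|\pa_wF(w)\|_1\le C\big(|\nu|^{-1}+\|w\|_3\big),\qquad
\|\pa_w^2F(w)\|_{-1}\le C\big(1+\|w\|_3\big).
\end{gathered}
\end{equation}
\end{proposition}

For $\nu\notin i\mathbb Q$ the formal unstable manifold is unique. So a change of coordinates
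tangent to the identity alters $S_j$ by a polynomial in $S_3,\dots,S_{j-1}$, with coefficients
holomorphic in $\nu$. It therefore preserves the active resonances. When
$S_3,\dots,S_{n-1}$ are holomorphic at $in/k$, it also preserves
\begin{equation}\label{eq:gnk}
g_{n,k}:=R_n^{[k]}\big|_{\nu=in/k}=-ik\operatorname*{Res}_{\nu=in/k}S_n^{[k]} .
\end{equation}
Note that $g_{n,1}=g_n$. From now on $S_j$ and $R_j$ refer to the coordinates of Proposition
\ref{pr:coord}. We write $S_{\le r}=\sum_{j\le r}S_je^{ju}$ and $S_{<n}=S_{\le n-1}$.

\subsection{Three solutions of the Hamilton--Jacobi equation}

\begin{proposition}\label{pr:jost}
There is $\vartheta>0$ such that, for $\nu\in\Sigma=\{|\arg\nu|\le\vartheta,\ \Re\nu\ge2\nu_*\}$,
equation \eqref{eq:HJ} has a solution $T^\un$ on $\{\Re u<2,\ |\Im u|<b'\}$ and a solution
$T^\st$ on $\{\Re u>-2,\ |\Im u|<b'\}$. They are holomorphic in $(u,\nu)$, real for real
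arguments, and satisfy
\[
\|T^{\un,\st}\|_3+\|\pa_uT^{\un,\st}\|_3\le C_1/|\nu| .
\]
The graphs $w=\pa_uT^{\un,\st}$ are the invariant manifolds. For $\Re u$ sufficiently
negative, $T^\un$ is the sum of the series $S$.
\end{proposition}

Put $D=T^\un-T^\st$. Subtracting the two equations gives
\begin{equation}\label{eq:D}
\nu\pa_\tau D+(1+A)\pa_uD=0,\qquad\|A\|_0\le C/|\nu| .
\end{equation}
For real $\nu$, the function $D$ is thus constant along curves which wind many times around
the cylinder as $u$ crosses $[-1,1]$. The primary homoclinic points are the critical points of
$D(\cdot,\tau)$, and the enclosed areas are differences of critical values. Therefore
\begin{equation}\label{eq:osc}
\AAA=\max_{[-1,1]\times\TT}D-\min_{[-1,1]\times\TT}D .
\end{equation}

\begin{proposition}\label{pr:ell}
One has $\sigma\ge b$. If $\nu_0$ is large enough and $\Im\nu\ge\nu_0$, equation \eqref{eq:HJ}
has a solution $T^+$ on $|\Im u|<b'$, holomorphic in $(u,\nu)$, with
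$\|\pa_uT^+\|_3\le C/|\nu|$ and $T^+\to0$ as $\Re u\to-\infty$. For every $s<\sigma$, as
$\Re\nu\to+\infty$ on the line $\Im\nu=\nu_0$,
\begin{equation}\label{eq:close}
\begin{aligned}
\|\pa_u(T^+-T^\un)\|_3&=\OO(e^{-s\Re\nu})&&\text{on }Y=(-\infty,0],\\
\|\pa_u(T^+-T^\st)\|_3&=\OO(e^{-s\Re\nu})&&\text{on }Y=[0,\infty).
\end{aligned}
\end{equation}
\end{proposition}

We fix such a $\nu_0>6$, irrational, and call $\ell$ the line $\Im\nu=\nu_0$, oriented to the
right.

\subsection{The behavior of $T^+$ at the saddle}

\begin{proposition}\label{pr:c}
Let $k\ge1$. Suppose that no $(n,l)$ with $l<k$ and $n>l\nu_0$ is active for the unstable
manifold. Then $g_{n,k}$ is defined for all $n>k\nu_0$, and it is nonzero exactly when $(n,k)$
is active. For $\Im\nu\ge\nu_0$, $\nu\notin i\mathbb Q$, the limit
\[
c_k(\nu)=\lim_{\Re u\to-\infty}e^{ik\nu u}\big(T^+-S_{\le k\Im\nu}\big)^{[k]}(u)
\]
exists. It has the following properties, with constants that may depend on $k$.
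\begin{enumerate}
\item On $\ell$ one has $|c_k(\nu)|\le C|\nu|e^{-kb|\Re\nu|}$. For $|\Im u|<b$ and $\Re u$
sufficiently negative,
\begin{equation}\label{eq:mellin}
G_k(u):=\sum_{n>k\nu_0}g_{n,k}e^{nu}=\frac k{2\pi}\int_\ell c_k(\nu)e^{-ik\nu u}\,d\nu ,
\end{equation}
and the series converges absolutely.
\item For $\nu\in\ell\cap\Sigma$, on $Y=(-\infty,0]$,
\begin{equation}\label{eq:cD}
|c_k(\nu)|+\|\pa_u(T^+-T^\un)\|_{k\nu_0-1/2}\le C\|\pa_u(T^+-T^\un)\|_0 .
\end{equation}
\end{enumerate}
\end{proposition}

For $k=1$ the hypothesis is empty.

\subsection{The difference between the invariant manifolds}

\begin{proposition}\label{pr:theta}
There is a holomorphic function $\Theta(\nu)=\OO(\nu^{-2})$ on $\Sigma$ such that the
following holds for every $s<b$.
\begin{enumerate}
\item For real $\nu$, $\AAA=4|\Theta(\nu)|+\OO(e^{-2s\nu})$. If $\nu$ and
$|\Theta(\nu)|e^{2s\nu}$ are large enough, there are exactly two primary homoclinic orbits and
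both are transversal.
\item For $\nu\in\ell\cap\Sigma$, $\Theta(\nu)=-c_1(\nu)+\OO(e^{-2s\Re\nu})$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{th:criterion}}\label{sec:pfcrit}

Under the hypothesis of Proposition \ref{pr:c}, estimates \eqref{eq:close} and \eqref{eq:cD}
give $c_k=\OO(e^{-s\Re\nu})$ as $\Re\nu\to+\infty$ on $\ell$, for all $s<\sigma$. By
\eqref{eq:mellin},
\begin{equation}\label{eq:strip}
\begin{gathered}
G_k\text{ continues analytically to }-b<\Im u<\sigma/k,\\
\text{and }G_k=\OO(e^{k\nu_0\Re u})\text{ on closed substrips of finite width.}
\end{gathered}
\end{equation}

Suppose that the unstable manifold has an active resonance $(n,k)$ with $n>k\nu_0$, and take
$k$ minimal. Then $G_k\not\equiv0$. All exponents in $G_k$ exceed $k\nu_0$, so the bound in
\eqref{eq:strip} shows that $G_k$ has infinitely many nonzero terms. Hence $m\le k$.

If $\sigma/k+b>2\pi$, the continuation of $G_k$ is $2\pi i$-periodic. Then
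$\sum g_{n,k}\xi^n$ is entire and $\OO(|\xi|^{k\nu_0})$, so it vanishes, which is a
contradiction. Thus $\sigma\le k(2\pi-b)$.

The same arguments apply to the time-reversed system, which has the same $\AAA$ and $a$. This
proves item 3. Letting $b\to a$ gives item 2.

Now let $m=\infty$. By item 3, Proposition \ref{pr:c} applies for all $k$. Fix
$\nu\in\ell\cap\Sigma$ and put $\Delta=T^+-T^\un$. For real $u\le0$ we have
$\nu\pa_\tau\Delta+(1+A)\pa_u\Delta=0$ with $A=\OO(e^u)$. By \eqref{eq:cD}, $\Delta$ and its
first derivatives are $\OO(e^{\beta u})$ for every $\beta$.

The map $Z=e^{i(\tau-\nu u)}$ sends the half-cylinder onto the punctured disc, and the equation
becomes
\[
(2\nu_0+i\bar\nu A)\,\bar Z\,\pa_{\bar Z}\Delta=i\nu A\,Z\,\pa_Z\Delta .
\]
So $\Delta$ is $C^1$ near $Z=0$, with $|\pa_{\bar Z}\Delta|\le\frac12|\pa_Z\Delta|$. By
Stoilow's factorization, it is a holomorphic function of a quasiconformal homeomorphism, and
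the inverse of such a homeomorphism is locally H\"older continuous \cite{AIM}. Since $\Delta$
vanishes to infinite order at $0$, it vanishes near $0$. By analyticity in $u$, $T^+=T^\un$.

The construction of $\pa_uT^+$ in Section \ref{sec:ell} commutes with time reversal, so
likewise $\pa_uT^+=\pa_uT^\st$. Hence $\pa_uD=0$ for $\nu\in\ell\cap\Sigma$, and so for all
$\nu\in\Sigma$. This proves item 1.\qed

\subsection{Computation of the area: proof of Theorem \ref{th:formula} and Corollary
\ref{cor:exp}}

The functions $G$ and $G_1$ differ by an entire function, whose contribution to $M$ is
$\OO(e^{-B\nu})$. So we may take $G=G_1$. Since $b<a$ is arbitrary, \eqref{eq:mellin} gives the
convergence and the continuation to $|\Im u|<a$.

Choose $s$ and $b$ with $B/2<s<b<a$. Take $\nu_1\in\ell\cap\Sigma$ and put
\[
Q(u)=-\frac1{2\pi}\int_{\nu_1+\RR_+}\Theta(\omega)e^{-i\omega u}\,d\omega .
\]
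By Propositions \ref{pr:c} and \ref{pr:theta}, $Q$ is holomorphic for $\Im u<s$, and $G-Q$ is
holomorphic for $-b<\Im u<2s$. Moving $\Gamma$ to the segment $\Im u=B$, we see that $G-Q$
contributes $\OO(e^{-B\nu})$ to $M$.

The path defining $Q$ can be rotated to the rays
$\ell_\pm=\nu_1+e^{\pm i\vartheta}\RR_+\subset\Sigma$. The ray $\ell_-$ continues $Q$ to
$\Im u<\Re u\tan\vartheta$, and $\ell_+$ continues it to $\Im u<-\Re u\tan\vartheta$. In both
half-planes $|Q(u)|\le C|e^{-i\nu_1u}|$. Hence $G$ continues along $\Gamma$ if
$B/L<\tan\vartheta$.

Let $\Gamma_\infty$ be obtained by prolonging both sides of $\Gamma$ to infinity. For large
real $\nu$, the added parts contribute $\OO(e^{-B\nu})$ to the integral of $Qe^{i\nu u}$. Use
$\ell_-$ on the right side of $\Gamma_\infty$ and $\ell_+$ on the left. Fubini's theorem and
Cauchy's formula give
\[
\int_{\Gamma_\infty}Q(u)e^{i\nu u}\,du
=-\frac1{2\pi i}\Big(\int_{\ell_-}-\int_{\ell_+}\Big)\frac{\Theta(\omega)}{\omega-\nu}\,d\omega
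=-\Theta(\nu).
\]
Thus $M=-\Theta+\OO(e^{-B\nu})$, and the theorem follows from Proposition \ref{pr:theta}.

For the corollary, \eqref{eq:strip} with $k=1$ gives $\sigma\le a_G$. If $B<\min(a_G,2a)$, we
can move $\Gamma$ to $\Im u=B$, and \eqref{eq:main} gives $\AAA=\OO(e^{-B\nu})$.\qed

\section{Coordinates and invariant manifolds: proof of Propositions \ref{pr:coord} and
\ref{pr:jost}}\label{sec:coord}

\subsection{Proof of Proposition \ref{pr:coord}}

\emph{Normalization at the saddle.} Assume $H_0(O)=0$, and let
$\pa_\tau\chi=H(\cdot\,;0)-H_0$. On any relatively compact part of $U$, the time-one map of
$\eps\chi$ turns the Hamiltonian into $H_0+\OO(\eps)$. In the new variables, $\gamma$ and
$v_\pm$ are $\OO(\eps)$-close to $O=(x_O,y_O)$ and to eigenvectors $v_\pm^0$. Their differential
equations then show that their $\tau$-derivatives are $\OO(\eps^2)$.

Consider the time-one maps of the polynomials of degree two, without constant term, in
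$\sin(x-x_O)$ and $y-y_O$. By the inverse function theorem, one of them sends $(O,v_\pm^0)$ to
$(\gamma,v_\pm)$. Its five coefficients are holomorphic in $\eps$ and $\OO(\eps)$, and their
$\tau$-derivatives are $\OO(\eps^2)$. So after this second change the Hamiltonian is still
$H_0+\OO(\eps)$.

Divide it by $\lambda$ and subtract its value at $O$. The result is $H_0/\lambda_0+\nu^{-1}K$,
where $K$ is holomorphic at $\nu=\infty$ and vanishes to third order at $O$.

\emph{Coordinates along the loop.} As a function of $\xi=e^u$, the curve $z_0(u/\lambda_0)$ is
a holomorphic immersion also at $\xi=0$ and $\xi=\infty$, because the flow on the local
invariant curves of $H_0$ is analytically linearizable. Choose the origin of time so that it
equals $O+\xi v_+^0+\OO(\xi^2)$.

Let $X$ be the union of the sector $|\arg\xi|\le b''$ and of small closed discs about $0$ and
$\infty$. Since $b''<\pi$, $q=\xi/(1+\xi)$ is a global coordinate near $X$. Call the immersion
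$\hat z(q)$.

The two components of $\hat z'$ have no common zero. By the B\'ezout identity for holomorphic
functions on a planar domain, there is a holomorphic vector $N(q)$ with $\det(\hat z',N)=1$.
Symmetrizing, we make $N$ real for real $q$. Adding $\hat z'$ times an affine function of $q$,
we make $N(0)$ and $N(1)$ eigenvectors of the saddle. The map
\[
(q,p)\mapsto\hat z(q)+\varphi N(q),\qquad\text{where }\ \varphi+\tfrac12\det(N',N)\varphi^2=p,
\]
is holomorphic for small $|p|$ and has Jacobian one. Define $w$ by $w\,du=p\,dq$, that is,
$w=q(1-q)p$.

On the loop $\dot u=1$, so $H_0/\lambda_0=w+\OO(p^2)$. By the choice of $N$, the remainder
vanishes to third order at $(q,p)=(0,0)$ and $(1,0)$. Hence $F=\sum_{l\ge0}F_l(q,\tau;\nu)p^l$
converges in a fixed disc, and
\[
F_0=\OO\big(\nu^{-1}q^3(1-q)^3\big),\qquad F_1=\OO\big(\nu^{-1}q^2(1-q)^2\big),\qquad
F_2=\OO\big(q(1-q)\big).
\]
These bounds hold together with two $\tau$-derivatives, hence in the Fourier norms. Since
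$|q(1-q)|$ is comparable to $e^{-|\Re u|}$, we obtain \eqref{eq:F} by estimating term by term.
The other assertions are clear from the construction.\qed

\subsection{Proof of Proposition \ref{pr:jost}}

Take $\vartheta$ so small that the wedge
\[
\mathcal W=\{\Re u<2,\ |\Im u|<b'+(2-\Re u)\tan2\vartheta\}
\]
lies in $\mathcal U$. For functions on $\mathcal W$ define
\[
(\GG^\un f)^{[k]}(u)=\int_{-\infty\cdot e^{-2i\vartheta\operatorname{sgn}k}}^0
e^{ik\nu t}f^{[k]}(u+t)\,dt ,\qquad\operatorname{sgn}0=0 .
\]
The points $u+t$ stay in $\mathcal W$, and $|e^{ik\nu t}|\le e^{-|k\nu t|\sin\vartheta}$ for
$\nu\in\Sigma$. So $(\nu\pa_\tau+\pa_u)\GG^\un=\mathrm{Id}$ and, for $\beta>0$,
\begin{equation}\label{eq:Gu}
\|\GG^\un f\|_\beta+\|\pa_u\GG^\un f\|_\beta\le C\|f\|_\beta .
\end{equation}
By \eqref{eq:F}, the map $w\mapsto-\pa_u\GG^\un F(w)$ is a contraction of a ball
$\|w\|_3\le C/|\nu|$ when $|\nu|$ is large. If $w$ is its fixed point, then
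$T^\un=-\GG^\un F(w)$ solves \eqref{eq:HJ}. It has the stated bound, holomorphy and reality.

On a translate of $\mathcal W$ far to the left, $F$ is $2\pi i$-periodic in $u$. There $w(u)$
and $w(u+2\pi i)$ are fixed points of the same contraction, so they agree. Thus $T^\un$ is a
holomorphic function of $\xi$ which is $\OO(\xi^3)$. It is therefore the sum of $S$, and it
defines the unstable manifold. Time reversal gives $T^\st$.\qed

\section{The third solution: proof of Proposition \ref{pr:ell}}\label{sec:ell}

\subsection{A technical lemma and the upper bound}

On a vertical segment $\{\Re u=\text{const},\ |\Im u|\le b\}$ and for $\nu\in\Sigma$, put
\[
[f]_\kappa=\sum_k\sup_ue^{\kappa(b-|\Im u|)\Re\nu}|f^{[k]}(u)| .
\]

\begin{lemma}\label{le:vert}
Let $l\in\{1,2\}$ and $0\le\kappa<l$. If $\nu\pa_\tau f+\pa_uf=h$ and $f^{[k]}=0$ for
$0<|k|<l$, then
\[
[\pa_uf]_\kappa+[\nu\pa_\tau f]_\kappa\le C\big([\pa_uf]_0+[h]_\kappa\big).
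\]
\end{lemma}

\begin{proof}
For $k\ge l$, as a function of $y=\Im u$,
\[
f^{[k]}(y)=e^{-k\nu(b-y)}f^{[k]}(b)-i\int_y^be^{-k\nu(y'-y)}h^{[k]}(y')\,dy' .
\]
Multiply by $k\nu$. For the first term use
$|k\nu f^{[k]}(b)|\le|\pa_uf^{[k]}(b)|+|h^{[k]}(b)|$. The integral operator then has weighted
norm at most $|k\nu|/((k-\kappa)\Re\nu)\le C$. For $k\le-l$ integrate from $y=-b$. Finally,
$\pa_uf=h-\nu\pa_\tau f$.
\end{proof}

Apply the lemma to \eqref{eq:D} on $\Re u=0$, with $h=-A\pa_uD$. For large $|\nu|$ the term
$[h]_\kappa$ is absorbed by the left-hand side. Hence
\begin{equation}\label{eq:upper}
[\pa_uD]_\kappa+[\nu\pa_\tau D]_\kappa\le C\qquad\text{for every }\kappa<1 .
\end{equation}
For real $\nu$, \eqref{eq:D} and \eqref{eq:osc} show that $\AAA$ is the oscillation of
$D(0,\cdot)$. So $\sigma\ge b$.

\subsection{Construction of $T^+$}

Let $\Im\nu\ge6$. On the strip $|\Im u|<b'$, or on $\RR$, define
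\[
(\GG f)^{[k]}(u)=
\begin{cases}
\displaystyle\phantom{-}\int_{-\infty}^0e^{ik\nu t}f^{[k]}(u+t)\,dt,&k\le0,\\[2mm]
\displaystyle-\int_0^{\infty}e^{ik\nu t}f^{[k]}(u+t)\,dt,&k>0,
\end{cases}
\]
and $\KK=\pa_u\GG$. Then $(\KK f)^{[k]}=f^{[k]}-ik\nu(\GG f)^{[k]}$. For $k\ne0$, the integral
has norm at most $1/(|k|\Im\nu-3)$ for the weight $e^{3|\Re u|}$, and it commutes with $\pa_u$.
Therefore
\[
\|\KK f\|_3\le\frac{3|\nu|}{\Im\nu}\|f\|_3,\qquad\|\KK f\|_3\le\|f\|_3+\|\pa_uf\|_3 .
\]
The second bound and \eqref{eq:F} give $\|\KK F(0)\|_3\le C/|\nu|$. Take
$C_0\ge\max(2C,3C_1)$. By the first bound, on the ball $\|w\|_3\le C_0/|\nu|$ the map
$w\mapsto-\KK F(w)$ has Lipschitz constant at most $3C(1+C_0)/\Im\nu$. This is at most $1/2$ if
$\Im\nu\ge\nu_0-1$ and $\nu_0$ is large.

Let $w^+$ be the fixed point and put $T^+=-\GG F(w^+)$. Then $\pa_uT^+=w^+$, and $T^+$ has the
stated properties.

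\subsection{Comparison with the invariant manifolds}

Let $0<s<s'<\sigma$ and $\tilde D=D-\langle D(0,\cdot)\rangle$. On $[-1,1]\times\TT$, this
function is holomorphic and bounded in $\nu\in\Sigma$. By \eqref{eq:osc} it is
$\OO(e^{-s'\nu})$ for real $\nu$. Apply the Phragm\'en--Lindel\"of principle to
$\tilde D\exp(s'\nu+is'\nu\cot\vartheta)$ in the upper half of $\Sigma$. It gives
$\tilde D=\OO(e^{-s'\Re\nu})$ on $\ell\cap\Sigma$.

By \eqref{eq:HJ} and Cauchy estimates in $u$, all derivatives of $\tilde D$ in $(u,\tau)$ are
bounded uniformly in $\nu$. Interpolating, we get $\|\tilde D\|_{C^3}=\OO(e^{-s''\Re\nu})$ on
$\ell\cap\Sigma$, for some $s''>s$.

Let $\chi(u)$ be smooth, with values in $[0,1]$, equal to $1$ for $u\le-1$ and to $0$ for
$u\ge1$. For real $u$ put
\[
\tilde T=\chi T^\un+(1-\chi)\big(T^\st+\langle D(0,\cdot)\rangle\big),\qquad
\tilde w=\pa_u\tilde T .
\]
For large $\Re\nu$ we have $\|\tilde w\|_3\le C_0/|\nu|$. The function $\tilde T$ solves
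\eqref{eq:HJ} with right-hand side
\[
r=\chi'\tilde D+F(\tilde w)-\chi F(\pa_uT^\un)-(1-\chi)F(\pa_uT^\st).
\]
This is supported in $|u|\le1$, and $\|r\|_3\le C\|\tilde D\|_{C^3}$.

Since $\tilde T$ is bounded and $e^{-ik\nu u}$ is unbounded on $\RR$ for $k\ne0$, we have
$\tilde w=\KK(r-F(\tilde w))$. The contraction estimate on $\RR$ gives
\[
\|w^+-\tilde w\|_3\le2\|\KK r\|_3\le|\nu|\,\|r\|_3=\OO(e^{-s\Re\nu}).
\]
Finally, $\tilde w$ differs by $\OO(\|\tilde D\|_{C^3})$ from $\pa_uT^\un$ on $u\le0$, and from
$\pa_uT^\st$ on $u\ge0$. This proves \eqref{eq:close}.\qed

\section{The behavior at the saddle: proof of Proposition \ref{pr:c}}\label{sec:c}

Suppose that $S_j$ has a pole at $ir$ with $r\ge\nu_0$, and take the least $j'\le j$ with this
property. By \eqref{eq:rec}, $j'=lr$ for an integer $l$, and $(j',l)$ is active. The hypothesis
forces $l\ge k$. Therefore
\begin{equation}\label{eq:hol}
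S_j\text{ is holomorphic where }\Im\nu\ge\nu_0\text{ and }k\Im\nu>j .
\end{equation}
This gives the assertions about $g_{n,k}$.

We argue by induction on $k$. For $l<k$ all $g_{n,l}$ with $n>l\nu_0$ vanish. By
\eqref{eq:mellin} and Fourier uniqueness, $c_l=0$ on $\ell$. The proof below shows that $c_l$ is
meromorphic, so we may assume
\[
c_1=\dots=c_{k-1}=0 .
\]
In this section constants may depend on $k$ and $\nu_0$.

\subsection{Estimates on a half-line}

On a half-line $u_0+(-\infty,0]$, with $\Re u_0=-L$ very negative and $|\Im u_0|\le b$, put
$|f|_\beta=e^{-\beta L}\|f\|_\beta$.

\begin{lemma}\label{le:half}
Let $\nu\pa_\tau f+\pa_uf=h$, and let $\beta>0$ with $\beta\notin\ZZ\Im\nu$. Suppose that
$e^{ij\nu u}f^{[j]}\to0$ as $\Re u\to-\infty$, for all $j$ with $j\Im\nu<\beta$. Then
\[
|\pa_uf|_\beta\le|\pa_uf|_0+\big(2+\Lambda|\nu|\big)|h|_\beta,\qquad
\Lambda=\sup_j\frac{|j|}{|\beta-j\Im\nu|}.
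\]
\end{lemma}

\begin{proof}
Integrate $(e^{ij\nu u}f^{[j]})'=e^{ij\nu u}h^{[j]}$ from $-\infty$ if $j\Im\nu<\beta$, and from
$u_0$ otherwise. In both cases the integral operator has weighted norm at most
$1/|\beta-j\Im\nu|$. Then use $\pa_uf^{[j]}=h^{[j]}-ij\nu f^{[j]}$, which also bounds
$|j\nu f^{[j]}(u_0)|$.
\end{proof}

Suppose that $S_{<n}$ is holomorphic near some value of $\nu$, and put $f=T^+-S_{<n}$. Then
\begin{equation}\label{eq:f}
\nu\pa_\tau f+\pa_uf=h,\qquad h=-R_ne^{nu}-A\pa_uf+r,\qquad|A|_1+|r|_{n+1}<\infty .
\end{equation}
We claim that, locally uniformly in $\nu$,
\begin{equation}\label{eq:boot}
|\pa_uf|_\beta<\infty\qquad\text{for all }\beta<\min(n,k\Im\nu).
\end{equation}
This holds for $\beta\le3$. Suppose it holds for $\beta$. Take $\beta'\le\beta+1$ with
$\beta'<\min(n,k\Im\nu)$ and $\beta'\notin\ZZ\Im\nu$. Then $|h|_{\beta'}<\infty$.

If $0<j\Im\nu<\beta'$, it follows that $e^{ij\nu u}f^{[j]}$ has a limit, which is continuous in
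$\nu$. For $\nu\notin i\mathbb Q$ this limit is $c_j$, which is zero because $j<k$. So the limit
is always zero. For $j\le0$ it is zero because $f\to0$. Lemma \ref{le:half} now gives
\eqref{eq:boot} for $\beta'$. Finitely many such steps prove the claim.

\subsection{The poles of $c_k$}

The strips $|k\Im\nu-n|<2/3$, $n\in\ZZ$, cover the half-plane $\Im\nu\ge\nu_0$. On such a strip,
$S_{<n}$ and $R_n$ are holomorphic by \eqref{eq:hol}. By \eqref{eq:f} and \eqref{eq:boot},
\[
(e^{ik\nu u}f^{[k]})'=-R_n^{[k]}e^{(n+ik\nu)u}+\OO(e^{\Re u/4}),
\]
locally uniformly in $\nu$. Hence
\[
e^{ik\nu u}f^{[k]}+R_n^{[k]}\,\frac{e^{(n+ik\nu)u}-1}{n+ik\nu}
\]
converges, as $\Re u\to-\infty$, to a holomorphic function $e_n(\nu)$ which does not depend on
$\Im u$. Subtracting the term $S_ne^{nu}$ from $f$ and using \eqref{eq:rec}, we find that $c_k$
exists and
\[
c_k(\nu)=e_n(\nu)+\frac{R_n^{[k]}(\nu)}{n+ik\nu}.
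\]
Thus $c_k$ is meromorphic in the half-plane. Its only possible poles are simple poles at
$\nu=in/k$, with residues $g_{n,k}/(ik)$.

\subsection{The growth of $c_k$}

Fix $d>0$ smaller than the distance from $\nu_0$ to $\frac1{k!}\ZZ$. Let $\nu$ be at distance at
least $d$ from $\frac i{k!}\ZZ$, with $\Im\nu\ge\nu_0$, and put $N=\lfloor k\Im\nu\rfloor+1$. Then
\[
|j+il\nu|\ge d\qquad\text{for }3\le j\le N,\ l\in\ZZ .
\]
For $1\le l\le k$ this follows from the choice of $\nu$. For the other $l$ it follows by taking
real parts.

We first bound $S_{\le N}$. Since $F$ is a convergent series in $(\xi,\eta)$, the estimates
\eqref{eq:F} also hold, uniformly in large $L$, for power series
$f=\sum_{j\ge\beta}f_j(\tau)\xi^j$ with the norms
\[
\|f\|'_\beta=\sum_{j,l}|f_j^{[l]}|e^{-(j-\beta)L}.
\]
Let $\KK_N$ multiply $f_j^{[l]}$ by $j/(j+il\nu)$ if $j\le N$, and by $0$ otherwise. By
\eqref{eq:rec}, $\pa_uS_{\le N}$ is the only solution of $w=-\KK_NF(w)$.

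We have $\|\KK_N\|\le N/d\le C|\nu|$ and
$\|\KK_NF(0)\|'_3\le d^{-1}\|\pa_uF(0)\|'_3\le C/|\nu|$. On a ball $\|w\|'_3\le2C/|\nu|$ we also
have $\|\pa_wF(w)\|'_0\le C'e^{-L}/|\nu|$. So this map is a contraction for all large $L$,
independently of $\nu$. Hence $\|\pa_uS_{\le N}\|'_3\le C/|\nu|$.

It follows that $f=T^+-S_{\le N}$ satisfies
\[
\nu\pa_\tau f+\pa_uf=h=r-A\pa_uf,\qquad|A|_1\le Ce^{-L}/|\nu|,\qquad
|r|_{N+1}+|\pa_uf|_0\le C .
\]
Here $-r$ is the part of degree greater than $N$ of $F(\pa_uS_{\le N})$, and $C$ does not depend
on $L$.

Take $\beta=k\Im\nu-1/2$, so that $\Lambda\le2k$ and $\beta+1\le N+1$. By \eqref{eq:boot} and its
proof, $|\pa_uf|_\beta$ is finite and Lemma \ref{le:half} applies. We fix $L$ so large that the
term $A\pa_uf$ is absorbed. This bounds $|\pa_uf|_\beta$, and hence $|h|_{\beta+1}$. Since
\[
c_k\,e^{-ik\nu u_0}=f^{[k]}(u_0)-\int_{-\infty}^0e^{ik\nu t}h^{[k]}(u_0+t)\,dt
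\]
and the integral is at most $2|h|_{\beta+1}$, we obtain
\begin{equation}\label{eq:key}
|\pa_uf|_\beta+|c_k\,e^{-ik\nu u_0}|\le C\big(|\pa_uf|_0+|\nu|\,|r|_{\beta+1}\big).
\end{equation}
Choosing $u_0=-L\pm ib$ gives
\begin{equation}\label{eq:growth}
|c_k(\nu)|\le C|\nu|\,e^{kL\Im\nu-kb|\Re\nu|}.
\end{equation}

For $\nu\in\ell\cap\Sigma$ we can repeat the argument with $T^\un$ in place of $S_{\le N}$,
because the two differ by $\OO(\xi^{N+1})$. Then $r=0$, and \eqref{eq:key} with $u_0=-L$ gives
\eqref{eq:cD}.

\subsection{The sum of the residues}

Estimate \eqref{eq:growth} holds on all lines $\Im\nu=\nu_0+j$, $j=0,1,\dots$, and on the circles
of radius $d$ about the poles. In particular $|g_{n,k}|\le Cne^{Ln}$.

Let $\Re u<-L$ and $|\Im u|<b$, and move the line of integration in \eqref{eq:mellin} to
$\Im\nu=\nu_0+j$. By \eqref{eq:growth}, the new integral tends to zero as $j\to\infty$. The pole
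at $in/k$ contributes
\[
\frac k{2\pi}\cdot2\pi i\cdot\frac{g_{n,k}}{ik}\,e^{nu}=g_{n,k}e^{nu}.
\]
This proves \eqref{eq:mellin} and completes the induction.\qed

\section{The first harmonic of the splitting: proof of Proposition
\ref{pr:theta}}\label{sec:harm}

Write $s=\kappa b$ with $0<\kappa<1$.

\subsection{Definition of $\Theta$}

Put $A^\un=\pa_wF(\pa_uT^\un)$ and $\LL^\un=\nu\pa_\tau+(1+A^\un)\pa_u$. By \eqref{eq:F} and
\eqref{eq:Gu}, the equation $\phi=-\GG^\un(A^\un(1+\pa_u\phi))$ has a solution $\phi^\un$,
holomorphic in $(u,\nu)$, with $\|\phi^\un\|_1+\|\pa_u\phi^\un\|_1\le C/|\nu|$. The functions
\[
v=u+\phi^\un,\qquad\theta^\un=\tau-\nu v
\]
satisfy $\LL^\un v=1$ and $\LL^\un\theta^\un=0$. Define
\[
I^\un[f](u)=-i\big\langle e^{-i\theta^\un}\pa_\tau f\big\rangle
=\big\langle f\,e^{-i\theta^\un}\pa_\tau\theta^\un\big\rangle .
\]
Integrating by parts in $\tau$, and using $\pa_\tau\theta^\un=(1+A^\un)\pa_uv$, we get
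\begin{equation}\label{eq:stokes}
\frac d{du}I^\un[f]=\big\langle e^{-i\theta^\un}\,\pa_uv\,\LL^\un f\big\rangle .
\end{equation}
We define $A^\st$, $\LL^\st$, $\phi^\st$, $\theta^\st$ and $I^\st$ in the same way from the other
end.

Put $\Theta(\nu)=I^\un[D](0)$. It is holomorphic on $\Sigma$. It is $\OO(\nu^{-2})$, because
$\nu\phi^\un$ is bounded and $\pa_\tau D=\OO(\nu^{-2})$ by \eqref{eq:D}.

\subsection{Real frequencies}

Let $\DD(v,\tau)$ be $D$ written in the variable $v$, on $|\Re v|\le1$, $|\Im v|\le b$. The change
of variables is $\OO(1/\nu)$-close to the identity on a larger rectangle. So, by Taylor's formula
and Cauchy estimates, it can be inverted and substituted with bounds in the Fourier norms. By
\eqref{eq:HJ},
\[
\LL^\un D=F(\pa_uT^\st)-F(\pa_uT^\un)+A^\un\pa_uD,
\]
which is quadratic in $\pa_uD$. Therefore
\[
\nu\pa_\tau\DD+\pa_v\DD=h=\mathcal B\,(\pa_v\DD)^2,\qquad\|\mathcal B\|_0\le C,\quad
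\|\pa_v\DD\|_0\le C/\nu .
\]

As in \eqref{eq:upper}, $[\pa_v\DD]_\kappa\le C$ on every vertical segment. Hence
$[h]_{2\kappa}\le C$. Lemma \ref{le:vert} with $l=2$ now shows that the sum of the harmonics
$|k|\ge2$ of $\DD$ is $\OO(e^{-2s\nu})$ for $|\Im v|\le1/\nu$. In that region also
$h=\OO(e^{-2s\nu})$, and we integrate the equations for $k=0,\pm1$ from $v=0$. We obtain there
\[
\DD=\text{const}+\Theta'e^{i(\tau-\nu v)}+\overline{\Theta'}e^{-i(\tau-\nu v)}+\OO(e^{-2s\nu}),
\qquad\Theta'=\DD^{[1]}(0).
\]
Inserting this in the definition of $\Theta$ gives $\Theta=\Theta'+\OO(e^{-2s\nu})$.

The formula for $\AAA$ follows from \eqref{eq:osc}. By Cauchy estimates, for real $v$ the
expansion can be differentiated twice in $\nu v$ with the same error. So, if $|\Theta|e^{2s\nu}$
is large, $\DD(\cdot,\tau)$ has exactly two critical points per step $2\pi/\nu$ of the Poincar\'e
map, and they are non-degenerate. This proves item 1.

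\subsection{Frequencies on the line $\ell$}

Let $\nu\in\ell\cap\Sigma$. Write $D=\Delta'-\Delta$, with $\Delta=T^+-T^\un$ and
$\Delta'=T^+-T^\st$. For real $u$ we have $|e^{-i\theta^{\un,\st}}|\le Ce^{-\nu_0u}$.

Since $s<\sigma$, estimates \eqref{eq:close} and \eqref{eq:cD} give, for $u\le0$,
\[
|\pa_u\Delta|+|\pa_\tau\Delta|\le Ce^{-s\Re\nu}e^{(\nu_0-1/2)u}.
\]
Moreover $e^{-i\theta^\un}=e^{-i\tau+i\nu u}(1+\OO(e^u))$. Hence $I^\un[\Delta](u)\to c_1(\nu)$ as
$u\to-\infty$. By \eqref{eq:F}, $|\LL^\un\Delta|\le Ce^{|u|}|\pa_u\Delta|^2$. Integrating
\eqref{eq:stokes} over $(-\infty,0]$ gives
\[
I^\un[\Delta](0)=c_1(\nu)+\OO(e^{-2s\Re\nu}).
\]

At the other end, $I^\st[\Delta'](u)\to0$ as $u\to+\infty$. The same integration over
$[0,\infty)$, using \eqref{eq:close}, gives $I^\st[\Delta'](0)=\OO(e^{-2s\Re\nu})$.

It remains to compare $I^\un$ with $I^\st$. The function $\psi=\phi^\un-\phi^\st$ satisfies
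\[
\nu\pa_\tau\psi+\pa_u\psi=-A^\un\pa_u\psi-(A^\un-A^\st)(1+\pa_u\phi^\st).
\]
On $\Re u=0$ we have $[A^\un-A^\st]_\kappa\le C[\pa_uD]_\kappa\le C$, by \eqref{eq:upper}. Lemma
\ref{le:vert} gives $[\nu\pa_\tau\psi]_\kappa\le C$. So $\nu\psi(0,\tau)=\delta+\OO(e^{-s\Re\nu})$,
where $\delta$ is bounded and independent of $\tau$. Since
$e^{-i\theta^\un}=e^{i\nu\psi}e^{-i\theta^\st}$,
\[
I^\un[\Delta'](0)=e^{i\delta}I^\st[\Delta'](0)
+\OO\big(e^{-s\Re\nu}\sup_\tau|\pa_\tau\Delta'(0,\tau)|\big)=\OO(e^{-2s\Re\nu}).
\]
Hence $\Theta=I^\un[\Delta'](0)-I^\un[\Delta](0)=-c_1+\OO(e^{-2s\Re\nu})$.\qed

\section{Mechanical systems: proof of Theorem \ref{th:rigid}}\label{sec:rigid}

The averaged system has an upper and a lower loop, both satisfying \textbf{HP2}. Suppose that
$m=\infty$. By Theorem \ref{th:criterion}, both are unsplit for small $\eps$. They are graphs
$y=p^\pm(x,\tau)$ over $0\le x\le2\pi$. We first continue them to all $\eps>0$, much as periodic
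tori are continued in \cite{AMS}. We then use the monotonicity of a version of the Calabi
invariant \cite{Cal} of the region between them.

\subsection{Continuation in $\eps$}

Let $p$ be one of the two graphs, for some $\eps>0$, and put $\Phi=\int_0^xp\,dx$. Invariance gives
\begin{equation}\label{eq:HJ2}
\pa_\tau\Phi+\eps H(x,\pa_x\Phi,\tau)=0 ,
\end{equation}
so $\pa_\tau\Phi=0$ at $x=0$ and $x=2\pi$.

Along orbits on the graph, $\varrho=\pa_xp$ solves $\dot\varrho=-\varrho^2-\pa_x^2V$ for all
$t\in\RR$. Since it does not blow up, $\varrho^2\le\max|\pa_x^2V|$. So $p$ and $\Phi$ are bounded
uniformly in $\eps$. Along the same orbits $\dot\Phi=p^2/2-V\ge|V|$. Therefore
\begin{equation}\label{eq:time}
\int_\RR|V|\,dt\le C,\qquad\text{with $C$ independent of $\eps$.}
\end{equation}

Let $(0,\eps_*)$ be the maximal interval on which this connection exists as a graph, and suppose
that $\eps_*<\infty$. Since $\pa_x^2V(0,\tau)<0$, the saddle is hyperbolic for all $\eps>0$. For
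$\eps$ near $\eps_*$ its local invariant manifolds are graphs over fixed intervals, and they depend
analytically on $\eps$.

By \eqref{eq:time}, the passage from the local unstable manifold to the local stable one takes a
bounded $\tau$-time as $\eps\uparrow\eps_*$. For each initial phase, the condition that the orbit
lie on the local stable manifold after a fixed $\tau$-time is an analytic identity in $\eps$. So it
holds in a neighborhood of $\eps_*$, uniformly in the phase. The slopes are bounded at $\eps_*$, so
the connection is still a graph nearby. This contradicts maximality.

Thus $p^\pm$ and $\Phi^\pm$ exist for all $\eps>0$, and they are smooth in $(x,\tau,\eps)$. Orbits on
the two graphs have different limits, so $p^-<p^+$ for $0<x<2\pi$.

\subsection{A monotone quantity}

Put $p_0=\sqrt{-2V}$. With double integrals over $(x,\tau)\in[0,2\pi]\times\TT$, define
\begin{align*}
\mathcal E(\eps)&=\iint\Big(\int_{p^-}^{p^+}H\,dy-\int_{-p_0}^{p_0}H\,dy\Big),\\
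\mathcal C(\eps)&=\frac12\iint\big(\pa_x\Phi^+\pa_\tau\Phi^+-\pa_x\Phi^-\pa_\tau\Phi^-\big)
+\eps\,\mathcal E(\eps).
\end{align*}
Since $H<0$ exactly for $|y|<p_0$, we have $\mathcal E\ge0$, with equality only if $p^\pm=\pm p_0$.

Two integrations by parts give
\[
\frac d{d\eps}\,\frac12\iint\pa_x\Phi\,\pa_\tau\Phi=\iint\pa_\tau\Phi\,\pa_\eps p .
\]
There are no boundary terms, because $\pa_\tau\Phi$ vanishes at both ends. By \eqref{eq:HJ2}, it
follows that $\mathcal C'=\mathcal E\ge0$. Also by \eqref{eq:HJ2}, $\mathcal C\to0$ as $\eps\to0$.

Now let $\eps\to\infty$. Along orbits, $\frac d{dt}\pa_\tau\Phi=-\pa_\tau V$, and
$|\pa_\tau V|\le C|V|$. So \eqref{eq:time} gives $|\pa_\tau\Phi^\pm|\le C$. That is,
$|H|\le C/\eps$ on both graphs.

Near $x=0$ and $x=2\pi$, where $\pa_x^2V<0$, we have $\pm p^\pm\ge0$ for every $\eps$. Away from
these points, $p^\pm$ cannot vanish for large $\eps$. Hence $p^\pm\to\pm p_0$ uniformly, and
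\[
\eps\,\mathcal E\le C\max_\pm\sup|p^\pm\mp p_0|\to0 .
\]
Put $\Phi_0=\int_0^xp_0\,dx$. The bounded functions $\pa_\tau\Phi^\pm$ converge weakly to
$\pm\pa_\tau\Phi_0$. So both integrals $\iint\pa_x\Phi^\pm\pa_\tau\Phi^\pm$ tend to
$\iint p_0\,\pa_\tau\Phi_0$, and $\mathcal C\to0$.

Thus $\mathcal C$ is nondecreasing and tends to zero at both ends of $(0,\infty)$. Hence
$\mathcal E\equiv0$ and $p^+=p_0$. By \eqref{eq:HJ2}, $\pa_\tau\Phi^+=0$. So $p_0$, and therefore
$V$, does not depend on $\tau$. The last assertion of the theorem follows from Theorem
\ref{th:criterion}.\qed

\end{document}
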